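\documentclass[11pt]{article}
\usepackage{amsfonts,amssymb,amsmath}

\newtheorem{prop}{Proposition}[section]
\newtheorem{rema}{Remark}[section]
\newtheorem{lemm}{Lemma}[section]
\newtheorem{theo}{Theorem}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\varepsilon}
\newcommand{\fim}{\hfill$\blacksquare$\medskip}
\newcommand{\pf}{\noindent\textbf{Proof. }}

\title{Finite time blow-up for the critical generalized KdV equation\\ below twice the mass of the solitary wave}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that a solution of $u_t+u_{xxx}+(u^5)_x=0$ blows up in finite time whenever its initial datum has negative energy, mass less than twice that of the solitary wave, and mild decay on the right. We also bound the lifespan. The datum is not assumed to be close to a solitary wave.
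\end{abstract}

\section{Introduction}

This paper concerns real solutions of the initial value problem (IVP)
\begin{equation}\label{KdV}
\left\{
\begin{array}{l}
u_t+u_{xxx}+(u^5)_x=0,\qquad x\in\R,\ t>0,\\
u(0,x)=u_0(x).
\end{array}\right.
\end{equation}
By Kenig, Ponce and Vega \cite{KPV}, each $u_0\in H^1(\R)$ generates a maximal solution $u\in C([0,T);H^1)$, which depends continuously on $u_0$ and inherits any additional regularity. If $T<\infty$, then $\|u_x(t)\|_{L^2}\to\infty$ as $t\to T$. The flow preserves the mass and the energy,
$$M(u)=\int u^2,\qquad E(u)=\frac12\int u_x^2-\frac16\int u^6 .$$
The solitary wave $Q(x-t)$, where $Q(x)=3^{1/4}\,\mathrm{sech}^{1/2}(2x)$, has zero energy and is extremal for the sharp Gagliardo--Nirenberg inequality (see Weinstein \cite{W})
\begin{equation}\label{GN}
\int f^6\le 3\left(\frac{M(f)}{M(Q)}\right)^2\int f_x^2 .
\end{equation}

The range $M(u_0)<M(Q)$ is now understood. Inequality \eqref{GN} gives global existence in $H^1$. The regularity was lowered to $H^s$ with $s>3/4$ by Fonseca, Linares and Ponce \cite{FLP}, with $s>3/5$ by Farah \cite{F}, and with $s>6/13$ by Miao, Shao, Wu and Xu \cite{MSWX}. Global existence and scattering in $L^2$ were recently obtained by Zhang, Liu and Li \cite{ZLL}; see also \cite{SR}.

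Much less is known above the threshold. For the critical Schr\"odinger equation, Glassey's virial argument \cite{G} shows that localized data of negative energy blow up in finite time. That argument has no known counterpart for \eqref{KdV}, and the available criteria require
\begin{equation}\label{small}
M(u_0)<M(Q)+\alpha_0
\end{equation}
for an unspecified small $\alpha_0>0$. Under \eqref{small}, Merle \cite{M} proved that $E(u_0)<0$ implies blow-up in finite or infinite time. Martel and Merle \cite{MM3} proved that the time is finite if, in addition, $\int_{x>r}u_0^2\lesssim r^{-6}$. Martel, Merle and Rapha\"el found the blow-up rate for well localized data near $Q$ in \cite{MMR1}, and showed in \cite{MMR3} that slowly decaying data can produce blow-up in infinite time. At larger mass, particular multi-bubble solutions were constructed by Combet and Martel \cite{CM} and by Lan and Yuan \cite{LY}. The two-bubble solution of \cite{LY} blows up in infinite time.

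The role of \eqref{small} is that, together with $E<0$, it keeps the solution close to a rescaled copy of $\pm Q$ at all times. Our purpose is to prove finite time blow-up in a range of masses where the conservation laws give no such closeness. Set
$$D_+(f)=\int_0^\infty\|f\|_{L^2(x>r)}\,dr,\qquad D(f)=\int_0^\infty\|f\|_{L^2(|x|>r)}\,dr .$$

\begin{theo}\label{T1}
Let $u_0\in H^1(\R)$ satisfy
\begin{equation}\label{hyp}
E(u_0)<0,\qquad M(u_0)<2M(Q).
\end{equation}
If $D_+(u_0)<\infty$, then the solution of \eqref{KdV} blows up in finite time. Moreover, if $M(u_0)\le m<2M(Q)$, then
\begin{equation}\label{life}
T\le C(m)\left(\frac{D(u_0)}{|E(u_0)|}+\frac1{|E(u_0)|^{3/2}}\right).
\end{equation}
\end{theo}

For instance, the datum $aQ$ blows up in finite time for every $1<a<\sqrt2$, and so does $ae^{-x^2}$ for $3^{3/8}<a<(6\pi)^{1/4}$. To our knowledge, this is the first criterion for finite time blow-up in \eqref{KdV} that is not perturbative. The condition $D_+(u_0)<\infty$ holds as soon as $\int_{x>r}u_0^2\lesssim r^{-\beta}$ for some $\beta>2$, so it is also weaker than the decay required in \cite{MM3} and \cite{MMR1}. We make no claim about masses $M(u_0)\ge2M(Q)$, or about the blow-up rate.

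The proof also describes what can happen without decay.

\begin{theo}\label{T2}
Assume \eqref{hyp} and $\int_0^T\|u_x(t)\|_{L^2}^2\,dt=\infty$, which is the case if $T=\infty$. Then there are a fixed sign and functions $\lambda(t)\to0$, $x(t)\to+\infty$ such that
$$\lambda(t)^{1/2}u\big(t,\lambda(t)\cdot+x(t)\big)\longrightarrow\pm Q\quad\text{in }\dot H^1\cap L^\infty\text{ as }t\to T .$$
\end{theo}

We label each point by the mass lying to its right, and follow weighted averages of the positions of these labels. This coordinate goes back at least to Benguria and Loss \cite{BL}. It was applied to \eqref{KdV}, for $M\le M(Q)$, in \cite{ZLL}, where the same completion of a square as in Proposition \ref{edge} appears. The idea of comparing the motion of different centers of a solution is due to Tao \cite{T}. Unlike \cite{T} and \cite{ZLL}, we use only the flux of mass, and never the flux of energy.

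The main tool is a sharp upper bound, valid for solutions of any size, on the speed of the rightmost portion of the mass. We use it twice. It first shows that a solution satisfying \eqref{hyp} that lives long enough must produce a solitary wave ahead of the rest of its mass. After that time, it yields a positive length which decreases at a rate comparable to $|E|$. This length plays the part of Glassey's variance.

The paper is organized as follows. Section 2 fixes notation and introduces the mass coordinate. Section 3 contains the weights and the bound on the speed. In Section 4 we show that a solitary wave emerges, and in Section 5 that it persists. The two theorems are proved in Section 6.

\section{Notations and preliminaries}

We write $\|\cdot\|$ and $(\cdot,\cdot)$ for the norm and the scalar product of $L^2$. Put $\kappa=2/\sqrt3$. Then
$$\kappa M(Q)=\pi,\qquad \int Q^6=3\int (Q')^2=\frac32M(Q).$$
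We fix $m\in[\frac32M(Q),2M(Q))$ and set $\Theta_0=\kappa m<2\pi$. \emph{All solutions below satisfy $M(u)\le m$ and $E=E(u)<0$.} The notation $a\lesssim b$ stands for $a\le Cb$, where $C$ may depend on $m$.

We shall often use Wirtinger's inequality $\|g'\|\ge\frac{\pi}{|I|}\|g\|$ for $g\in H^1_0(I)$. Equality holds only for multiples of the first Dirichlet eigenfunction.

Let $\Lambda f=\frac12f+yf'$ and $Lf=-f''+f-5Q^4f$. Then
$$LQ'=0,\qquad L\Lambda Q=-2Q,\qquad LQ=-4Q^5,\qquad (Q,\Lambda Q)=0 .$$
Define also
$$H(f)=\int\big(3(f')^2+f^2-5Q^4f^2+20\,yQ'Q^3f^2\big)\,dy .$$
We quote two coercivity estimates. The one for $L$ is \cite[Lemma 2.1]{MMR1}. The one for $H$ is due to Martel and Merle \cite[Proposition 4]{MM1}; see also \cite[Section 3]{MMR1}.

\begin{lemm}\label{coer}
There is $\mu\in(0,1)$ such that, for all $f\in H^1(\R)$,
$$\min\{(Lf,f),H(f)\}\ge\mu\|f\|_{H^1}^2-\frac1\mu\big[(f,Q)^2+(f,\Lambda Q)^2+(f,y\Lambda Q)^2\big].$$
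\end{lemm}

We now introduce the mass coordinate. For $0\ne f\in H^1(\R)$, let
$$\theta_f(x)=\kappa\int_x^\infty f^2,\qquad\Theta=\kappa M(f).$$
For $0<\theta<\Theta$, define the position and the density of the label $\theta$ by
$$\xi_f(\theta)=\max\{x:\theta_f(x)=\theta\},\qquad\rho_f(\theta)=f(\xi_f(\theta))^2 .$$
The function $\xi_f$ is decreasing. We extend $\rho_f$ by zero, and drop the subscript when no confusion can arise. As an example, $\theta_Q(x)=2\arctan e^{-2x}$ and $\rho_Q(\theta)=\sqrt3\sin\theta$ on $(0,\pi)$.

\begin{lemm}\label{coord}
We have $\rho\in H^1_0(0,\Theta)$, $\xi'=-1/(\kappa\rho)$ on $\{\rho>0\}$, and for bounded $\psi$,
$$\int\psi\rho^2\,d\theta=\kappa\int\psi(\theta_f)f^6\,dx,\qquad\int\psi(\rho')^2\,d\theta=3\kappa\int\psi(\theta_f)f_x^2\,dx .$$
\end{lemm}

\pf The map $\theta_f$ sends each component of $\{f\ne0\}$ diffeomorphically onto an open interval. These intervals are disjoint, their total length is $\Theta$, and $\rho$ vanishes off their union. On each of them $\rho'=-2f_x/(\kappa f)$, and $\rho$ tends to zero at the endpoints. We change variables and sum, using that $4/\kappa=3\kappa$ and that $f_x=0$ almost everywhere on $\{f=0\}$. \fim

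In particular $\|\rho'\|^2-\|\rho\|^2=6\kappa E(f)$. For our solutions, $\rho(t)=\rho_{u(t)}$ therefore satisfies
\begin{equation}\label{neg}
\|\rho'(t)\|<\|\rho(t)\|,\qquad\|\rho(t)\|^2\ge6\kappa|E| ,
\end{equation}
and Wirtinger's inequality gives $\pi<\Theta\le\Theta_0$.

Given a weight $\psi$, with primitive $\Psi(\theta)=\int_0^\theta\psi$, define
\begin{equation}\label{X}
X_\psi(f)=\int_0^\Theta\psi(\theta)\xi_f(\theta)\,d\theta=\int_\R\big(\Psi(\theta_f(x))-\Psi(\Theta)\mathbf 1_{x<0}\big)\,dx .
\end{equation}
The two expressions agree by Fubini's theorem. The evolution of $X_\psi$ is governed by the quadratic form
$$P_\psi(g)=\int\Big[-\psi\,(g')^2+\Big(\frac23\psi''+\frac53\psi\Big)g^2\Big]d\theta .$$

\begin{prop}\label{law}
Let $\psi\in C^{1,1}([0,\Theta])$ vanish near $\Theta$. Assume either that $\psi$ vanishes near $0$, or that $\psi\ge0$ and $X_\psi(u_0)<\infty$. Then $X_\psi(u(t))$ is finite on $[0,T)$, and
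$$X_\psi(u(t_2))-X_\psi(u(t_1))=\int_{t_1}^{t_2}P_\psi(\rho(t))\,dt .$$
\end{prop}

\pf For a smooth solution, the local conservation of mass says that $\theta=\theta_{u(t)}(x)$ satisfies
$$\theta_x=-\kappa u^2,\qquad\theta_t=\kappa\Big((u^2)_{xx}-3u_x^2+\frac53u^6\Big).$$
Let $\chi_k=\chi(\cdot/k)$ be smooth cutoffs increasing to $1$. One integration by parts gives
$$\frac d{dt}\int\chi_k\Psi(\theta)=\kappa\int\chi_k\Big[\psi(\theta)\Big(\frac53u^6-3u_x^2\Big)+\frac\kappa2\psi'(\theta)(u^4)_x\Big]-\kappa\int\chi_k'\psi(\theta)(u^2)_x .$$
After integration in time, this identity extends to $H^1$ solutions by continuous dependence. Now let $k\to\infty$. The last term is $O(1/k)$. The last integrand in \eqref{X} vanishes near $-\infty$ and is nonnegative near $+\infty$, so monotone convergence applies on the left. Finally,
$$\frac\kappa2\int\psi'(\theta)(u^4)_x=\frac{\kappa^2}2\int\psi''(\theta)u^6=\frac23\int\psi''(\theta)u^6,$$
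and Lemma \ref{coord} completes the proof. \fim

\section{Weighted position functional}

We look for weights for which $P_\psi$ is a multiple of $\int g^2$ minus a perfect square.

\begin{lemm}\label{weight}
For $0<\ell\le\pi$ there is $\psi_\ell\in C^{1,1}_{loc}(0,\infty)$, vanishing on $[\ell,\infty)$ and strictly decreasing on $(0,\ell)$, such that
\begin{equation}\label{ode}
\psi_\ell''+\frac32\cot\theta\;\psi_\ell'+\psi_\ell=1\quad\text{on }(0,\ell).
\end{equation}
Moreover, $\psi_\ell(\theta)=O(\theta^{-1/2})$ as $\theta\to0$, and
\begin{equation}\label{mean}
\int_0^\ell\psi_\ell\,d\theta=\ell-\frac12\sin2\ell .
\end{equation}
\end{lemm}

\pf The function $w(\theta)=1+\sin^2\theta$ solves
$$(w'\sin^{-3/2}\theta)'+w\sin^{-3/2}\theta=0 .$$
By reduction of order, so does
$$h(\theta)=-w(\ell)\,w(\theta)\int_\theta^\ell\frac{\sin^{3/2}\vartheta}{w(\vartheta)^2}\,d\vartheta<0 .$$
Define $\psi_\ell$ on $(0,\ell]$ by $\psi_\ell'=h\sin^{-3/2}\theta$ and $\psi_\ell(\ell)=0$. The left side of \eqref{ode} is then $h'\sin^{-3/2}\theta+\psi_\ell$. Its derivative vanishes and its limit at $\ell$ is $1$, which proves \eqref{ode}.

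Near $\ell$ we have $\psi_\ell'=O(\ell-\theta)$, also when $\ell=\pi$. Hence $\psi_\ell''$ is bounded there by \eqref{ode}. Near $0$ we have $\psi_\ell'=O(\theta^{-3/2})$.

Finally, multiply \eqref{ode} by $\sin^2\theta$ and integrate by parts. The boundary terms vanish, and
$$(\sin^2\theta)''-\tfrac32(\sin\theta\cos\theta)'+\sin^2\theta=\tfrac12 .$$
Thus $\int_0^\ell\psi_\ell=2\int_0^\ell\sin^2\theta\,d\theta$, which is \eqref{mean}. \fim

For $0<\eta<\ell$, put $\psi_{\ell,\eta}(\theta)=\psi_\ell(\theta+\eta)$. These weights belong to $C^{1,1}([0,\infty))$, and increase to $\psi_\ell$ as $\eta\downarrow0$.

\begin{prop}\label{edge}
If $g\in H^1(0,\ell)$ and $g(0)=0$, then $\displaystyle P_{\psi_{\ell,\eta}}(g)\le\frac23\int_0^\ell g^2$.
\end{prop}

\pf Write $\psi=\psi_{\ell,\eta}$ and $k=\cot(\theta+\eta)$, so that $k'+k^2=-1$. The function $\psi kg^2$ vanishes at $0$ and at $\ell-\eta$. Therefore, on $(0,\ell-\eta)$,
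$$\int\psi(g')^2=\int\psi(g'-kg)^2+\int(\psi-k\psi')g^2 .$$
By \eqref{ode}, we conclude that
$$P_\psi(g)=\frac23\int_0^{\ell-\eta}g^2-\int_0^{\ell-\eta}\psi\,(g'-kg)^2 .$$
\fim

The first consequence is the bound on the speed announced in the introduction.

\begin{prop}\label{speed}
Assume $D_+(u_0)<\infty$. Then $X(t)=X_{\psi_\pi}(u(t))$ is finite, $X(0)\le CD_+(u_0)$, and
$$X(t_2)-X(t_1)\le\frac23\int_{t_1}^{t_2}\!\!\int_0^\pi\rho^2\,d\theta\,dt,\qquad0\le t_1\le t_2<T .$$
\end{prop}

\pf The primitive of $\psi_\pi$ is $O(\theta^{1/2})$, so \eqref{X} gives the upper bound for $X(0)$. Since $\Theta>\pi$, the function $\xi_{u(t)}$ is bounded below on $(0,\pi)$. We apply Propositions \ref{law} and \ref{edge} to $\psi_{\pi,\eta}$, and let $\eta\downarrow0$ by monotone convergence. \fim

The second consequence concerns a block of mass whose labels all have the same mean velocity $c$. The measure $S$ below stands for its mean kinetic energy. This is where the threshold $2M(Q)$ appears.

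\begin{prop}\label{rigid}
Let $I$ be an open interval with $|I|<2\pi$, let $0\ne g\in H^1_0(I)$, and let $S$ be a finite measure on $I$ with $S\ge(g')^2d\theta$. Suppose that, for some constant $c$,
\begin{equation}\label{block}
\frac23(g^2)''+\frac53g^2-S=c\quad\text{in }\mathcal D'(I).
\end{equation}
Then $S(I)\ge\int_Ig^2$, and the inequality is strict unless $|I|=\pi$.
\end{prop}

\pf For $|I|\le\pi$ this is Wirtinger's inequality. So let $I=(0,2\ell)$ with $\pi<2\ell<2\pi$, and put $R=g^2$.

By \eqref{block}, $R'$ has bounded variation, and hence has limits at the endpoints. Since $R(\theta)\le\theta\int_0^\theta(g')^2=o(\theta)$, both $R$ and $R'$ vanish at $0$. The same holds at $2\ell$. We may therefore test \eqref{block} against any $\psi\in C^{1,1}(\overline I)$, and obtain
\begin{equation}\label{test}
c\int_I\psi=\int_I\Big(\frac23\psi''+\frac53\psi\Big)R-\int_I\psi\,dS .
\end{equation}
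If $\psi\ge0$, the right side is at most $P_\psi(g)$. We use this for $\psi_{\ell,\eta}(\theta)$ and for $\psi_{\ell,\eta}(2\ell-\theta)$, add the results, and let $\eta\downarrow0$. Proposition \ref{edge} and \eqref{mean} give
$$c\,(2\ell-\sin2\ell)\le\frac23\int_IR .$$
Suppose that $S(I)\le\int_IR$. Then \eqref{test} with $\psi=1$ gives $2\ell c\ge\frac23\int_IR>0$. The two inequalities force $\sin2\ell\ge0$, which is false. \fim

\section{Emergence of a solitary wave}

We measure time by the quantity
$$N(t)=\int_0^t\|\rho(t')\|^2\,dt'\ge6\kappa|E|\,t .$$
By Proposition \ref{law} and \eqref{neg}, the labels travel a distance $O(N(t))$. We shall observe the solution at this length scale. The statement is given for sequences, as needed for \eqref{life}.

\begin{prop}\label{entry}
Let $u_n$ be solutions with $E(u_n)=-1$ and $\kappa M(u_n)\to\Theta\in[\pi,\Theta_0]$. Let $t_n$ belong to the lifespan of $u_n$, and let $N_n$ be the value of $N(t_n)$ for $u_n$. Assume that
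\begin{equation}\label{start}
N_n\to\infty,\qquad\xi_{u_n(0)}/N_n\to0\quad\text{locally uniformly on }(0,\Theta).
\end{equation}
Then, along a subsequence, there are $t_n'\in[0,t_n]$, $\lambda_n>0$, $x_n\in\R$ and signs such that $v_n=\pm\lambda_n^{1/2}u_n(t_n',\lambda_n\cdot+x_n)$ satisfies
\begin{equation}\label{conv}
\|v_n'-Q'\|\to0,\qquad\|v_n-Q\|_{L^2(-a,\infty)}\to0\quad\text{for every }a>0 .
\end{equation}
\end{prop}

\pf \textbf{Step 1: passage to the limit.} For $u_n$ we use the time $\tau=N(t)/N_n\in[0,1]$, and set $r_n(\tau)=\rho_n(t)/\|\rho_n(t)\|$. By \eqref{neg}, $r_n(\tau)$ belongs to
$$K=\{r\in H^1_0(0,2\pi):\ r\ge0,\ \|r\|=1,\ \|r'\|\le1\},$$
a compact subset of $C([0,2\pi])$. Along a subsequence, in the sense of measures,
\begin{align*}
d\tau\otimes\delta_{r_n(\tau)}&\rightharpoonup d\tau\otimes\nu_\tau&&\text{on }[0,1]\times K,\\
(r_n')^2\,d\tau\,d\theta&\rightharpoonup d\tau\otimes S_\tau&&\text{on }[0,1]\times[0,2\pi].
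\end{align*}
Here $\nu_\tau$ is a probability measure, carried by functions that vanish on $[\Theta,2\pi]$, and $S_\tau$ has total mass at most $1$.

Put $R_\tau=\int_Kr^2\,d\nu_\tau(r)$ and $g_\tau=\sqrt{R_\tau}$. Then $\int R_\tau=1$. For almost every $\tau$ we have $g_\tau\in H^1_0(0,\Theta)$ and
\begin{equation}\label{lsc}
(g_\tau')^2d\theta\le\Big(\int_K(r')^2d\nu_\tau\Big)d\theta\le S_\tau .
\end{equation}
The first inequality follows from Cauchy--Schwarz. The second holds because $r\mapsto\int\phi\,(r')^2$ is lower semicontinuous on $K$ for each continuous $\phi\ge0$.

For $\psi\in C_c^\infty(0,\Theta)$, let $Y^n_\psi(\tau)=X_\psi(u_n(t))/N_n$. By Proposition \ref{law}, its derivative is $P_\psi(r_n(\tau))$, which is uniformly bounded. By \eqref{start}, $Y_\psi^n(0)\to0$. Hence $Y^n_\psi$ converges uniformly to the Lipschitz function
$$Y_\psi(\tau)=\int_0^\tau\langle V_{\tau'},\psi\rangle\,d\tau',\qquad\text{where }V_\tau=\frac23R_\tau''+\frac53R_\tau-S_\tau .$$

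\textbf{Step 2: for almost every $\tau$, $V_\tau$ is locally constant on $\{R_\tau>0\}$.} Let $\Delta\subset(0,\Theta)$ be a compact interval, and let $\psi$ have mean zero and support in the interior of $\Delta$. The function $h_\Delta(r)=\min_\Delta r$ is continuous on $K$. By Lemma \ref{coord}, the oscillation of $\xi$ on $\Delta$ is at most $|\Delta|/(\kappa\min_\Delta\rho)$. Therefore
$$|Y_\psi^n(\tau)|\,h_\Delta(r_n(\tau))\le\frac{C_\psi}{N_n\|\rho_n(t)\|},$$
and the right side tends to zero uniformly by \eqref{neg}. In the limit,
$$|Y_\psi(\tau)|\int_Kh_\Delta\,d\nu_\tau=0\quad\text{for almost every }\tau .$$
The derivative of a Lipschitz function vanishes almost everywhere on its zero set. Thus $\langle V_\tau,\psi\rangle=0$ for almost every $\tau$ such that $\int h_\Delta\,d\nu_\tau>0$.

We apply this to all $\Delta$ with rational endpoints and, for each of them, to a countable $C^2$-dense set of such $\psi$. Outside a single null set of $\tau$, it follows that $V_\tau$ is constant in the interior of $\Delta$ whenever $\int h_\Delta\,d\nu_\tau>0$. By monotone convergence, each point with $R_\tau(\theta)>0$ is interior to such an interval.

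\textbf{Step 3: identification of $\nu_\tau$.} By Step 2 and \eqref{lsc}, Proposition \ref{rigid} applies to $g_\tau$ on every component $I$ of $\{R_\tau>0\}$. On the other hand,
$$\sum_IS_\tau(I)\le1=\sum_I\int_IR_\tau .$$
So equality holds for each component, and each has length $\pi$. Since $\Theta<2\pi$, there is exactly one, say $I=(\alpha,\alpha+\pi)$ with $\alpha=\alpha(\tau)\in[0,\Theta-\pi]$.

Now $\nu_\tau$-almost every $r$ belongs to $K\cap H^1_0(I)$. By the equality case of Wirtinger's inequality, this set consists of the single function
$$\sigma_\alpha(\theta)=\sqrt{2/\pi}\,\sin(\theta-\alpha)\,\mathbf 1_I(\theta).$$
Hence $\nu_\tau=\delta_{\sigma_\alpha}$. Comparing total masses in \eqref{lsc}, we get $S_\tau=(\sigma_\alpha')^2d\theta$. A direct computation then gives $V_\tau=\frac2{3\pi}\mathbf 1_I$.

\textbf{Step 4: the solitary wave is in front.} If $0\le\phi\in C_c^\infty(0,\Theta)$, then $X_{\phi'}\ge0$, because $\xi$ is decreasing. Thus $Y_{\phi'}(1)\ge0$. By Step 3, this means that
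$$\theta\longmapsto\big|\{\tau\in[0,1]:\alpha(\tau)<\theta<\alpha(\tau)+\pi\}\big|$$
agrees almost everywhere on $(0,\Theta)$ with a nonincreasing function. It equals $1$ on the nonempty interval $(\Theta-\pi,\pi)$, and therefore almost everywhere on $(0,\pi)$. So $\alpha(\tau)=0$ for almost every $\tau$.

It follows that $\int_0^1\|r_n(\tau)-\sigma_0\|_{L^\infty}d\tau\to0$. We can thus choose times $t_n'$ at which $r_n\to\sigma_0$ uniformly.

\textbf{Step 5: return to the variable $x$.} Choose $\lambda_n$, $x_n$ and the sign so that $\|\rho_{v_n}\|=\|\rho_Q\|$, $\xi_{v_n}(\pi/2)=0$ and $v_n(0)\ge0$. Then $\rho_{v_n}\to\rho_Q$ uniformly. By Lemma \ref{coord}, $\xi_{v_n}\to\xi_Q$ locally uniformly on $(0,\pi)$. Hence $\theta_{v_n}\to\theta_Q$ and $v_n^2=\rho_{v_n}(\theta_{v_n})\to Q^2$ locally uniformly on $\R$. Since $Q>0$, we obtain $v_n\to Q$ locally uniformly. Moreover,
$$3\kappa\|v_n'\|^2\le\|\rho_{v_n}\|^2=3\kappa\|Q'\|^2,\qquad\kappa\int_{-a}^\infty v_n^2=\theta_{v_n}(-a)\to\kappa\int_{-a}^\infty Q^2 .$$
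These relations turn weak convergence into the strong convergence \eqref{conv}. \fim

\section{Trapping near the solitary wave}

We next show that the configuration \eqref{conv} persists. The method is the localized virial estimate of Martel and Merle \cite{MM2}, with a correction similar to those used in \cite{MMR1}. We give the details because our remainder is not small in $L^2$: it may carry almost all of a second mass $M(Q)$ on the left.

Let $A$ be a large absolute constant, to be fixed below, and set
$$\omega=1+\tanh(y/A),\qquad\zeta=\mathrm{sech}(y/A),\qquad\|\e\|_*^2=\int\e_y^2+\int\omega\e^2 .$$
Note that $\zeta^2\le2\omega$. On bounded subsets of $L^2$ we have $\|\e\|_{L^\infty}^2\lesssim\|\e\|_*$, and \eqref{conv} is equivalent to $\|v_n-Q\|_*\to0$.

As long as a rescaled translate of $u(t)$ is close to $Q$ in $L^\infty$, the implicit function theorem provides $C^1$ functions $\lambda(t)>0$ and $x(t)$ such that
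\begin{equation}\label{dec}
\e(t,y)=\lambda^{1/2}u(t,\lambda y+x(t))-Q(y)\quad\text{satisfies}\quad(\e,\Lambda Q)=(\e,y\Lambda Q)=0 .
\end{equation}
Indeed, the Jacobian matrix at $Q$ is $\|\Lambda Q\|^2$ times the identity. Define
$$\frac{ds}{dt}=\lambda^{-3},\qquad p=\frac{\lambda_s}\lambda,\qquad q=\frac{x_s}\lambda-1,\qquad b=(\e,Q),\qquad z=\zeta\e .$$
With $F=(Q+\e)^5-Q^5-5Q^4\e$, equation \eqref{KdV} becomes
$$\e_s=(L\e-F)_y+p\,\Lambda(Q+\e)+q\,(Q+\e)_y .$$
For a Schwartz function $G$, this gives
\begin{equation}\label{pair}
\frac d{ds}(\e,G)=-(\e,LG')+p(\Lambda Q,G)+q(Q',G)-p(\e,\Lambda G)-q(\e,G')+(F,G').
\end{equation}
Taking $G=\Lambda Q$, $G=y\Lambda Q$ and $G=Q$, we find, with constants independent of $A$,
\begin{equation}\label{mod}
|p|+|q|+|b|\lesssim\|z\|,\qquad|b_s|\lesssim\|z\|^2 .
\end{equation}

\begin{prop}\label{trap}
There is $\gamma=\gamma(m)>0$ with the following property. For every small $\delta>0$ there is $\delta_0>0$ such that, if
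$$\|\lambda_1^{1/2}u(t_1,\lambda_1\cdot+x_1)-Q\|_*\le\delta_0$$
for some $t_1$, $\lambda_1$, $x_1$, then the decomposition \eqref{dec} exists on all of $[t_1,T)$. On that interval,
\begin{equation}\label{trapped}
\|\e\|_*\le\delta,\qquad\int\|z\|_{H^1}^2\,ds\le1,
\end{equation}
and
\begin{equation}\label{b}
b\ge\lambda^2|E|+\gamma\|\e_y\|^2-C\|z\|^2 .
\end{equation}
\end{prop}

\pf We work on an interval starting at $t_1$ on which $\|\e\|_*\le\delta$. We choose first $A$ large and then $\delta$ small. Constants are independent of $A$ unless they carry it as a subscript.

\textbf{Step 1: virial estimate.} Let $\varphi=A\tanh(y/A)$, so that $\varphi'=\zeta^2$. Integrating by parts, which is justified by approximation with smooth solutions, we get
\begin{equation}\label{vir}
\begin{split}
\frac d{ds}\int\varphi\e^2={}&-\int\big(3\varphi'\e_y^2+\varphi'\e^2-5\varphi'Q^4\e^2+20\varphi Q'Q^3\e^2-\varphi'''\e^2\big)\\
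&+2p(\varphi\e,\Lambda Q)+2q(\varphi\e,Q')\\
&-p\int y\varphi'\e^2-q\int\varphi'\e^2-2\int\varphi\e F_y .
\end{split}
\end{equation}

For the first line, we use $\int\zeta^2\e_y^2=\int z_y^2+\int(\zeta''/\zeta)z^2$, together with
$$\Big|\frac{\zeta''}{\zeta}\Big|+\Big|\frac{\varphi'''}{\varphi'}\Big|\lesssim A^{-2},\qquad\Big|\frac\varphi{\varphi'}-y\Big|+\Big|\frac1\zeta-1\Big|\lesssim A^{-2}(1+|y|)^3e^{2|y|/A}.$$
Thus the first line equals $-H(z)+O(A^{-2}\|z\|^2)$. The same bounds and \eqref{dec} show that $(z,\Lambda Q)$, $(z,y\Lambda Q)$ and $(z,Q)-b$ are $O(A^{-2}\|z\|)$.

In the second line, replacing $\varphi$ by $y$ costs $O(A^{-2}\|z\|^2)$. By \eqref{dec}, $(\e,y\Lambda Q)=0$ and $(\e,yQ')=-b/2$. So what remains is $O(|b|\,\|z\|)$.

The third line is $O_A(\|\e\|_{L^\infty}\|z\|^2)$. For its first two terms, this follows from \eqref{mod} and
$$\int(1+|y|)\zeta^2\e^2\le C_A\|\e\|_{L^\infty}\|z\| .$$
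For the last term, note that $F$ is a sum of terms $f\e^k$, where $2\le k\le5$ and $f$ is a multiple of $Q^{5-k}$. Each of them satisfies
$$\int\varphi\e\,(f\e^k)_y=\frac1{k+1}\int(\varphi f'-k\varphi'f)\,\e^{k+1},\qquad|\varphi f'|+|\varphi'f|\lesssim\zeta^2 .$$

Lemma \ref{coer} now yields, with $C_1$ independent of $A$,
\begin{equation}\label{vir2}
\frac d{ds}\int\varphi\e^2\le-\frac\mu2\|z\|_{H^1}^2+C_1b^2 .
\end{equation}

\textbf{Step 2: removal of the term $b^2$.} The function $g(y)=\int_0^y\Lambda Q$ is odd and bounded. Let $G=g\zeta^2$ and $J=(\e,G)$, so that $|J|\le C_A\|z\|$. Since $L\Lambda Q=-2Q$, we have
$$LG'=-2Q+O(A^{-1}\zeta^2).$$
Also $(\Lambda Q,G)=0$ by parity, and $(Q',G)=O(A^{-2})$ because $(Q',g)=-(Q,\Lambda Q)=0$. As $\|\zeta\|\lesssim A^{1/2}$, formula \eqref{pair} gives
$$J_s=2b+O(A^{-1/2}\|z\|)+O_A(\|z\|^2).$$
By \eqref{mod}, it follows that
\begin{equation}\label{bJ}
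(bJ)_s=2b^2+O(A^{-1/2}\|z\|^2)+O_A(\|z\|^3).
\end{equation}

Define
$$W_0=2b+\int\omega\e^2,\qquad W=W_0-\frac{C_1}A\,bJ .$$
The quantity $2b+\int\e^2=M(u)-M(Q)$ is conserved, so $W_0$ differs from $A^{-1}\int\varphi\e^2$ by a constant. From \eqref{vir2} and \eqref{bJ} we obtain
\begin{equation}\label{W}
A\,W_s\le-\frac\mu4\|z\|_{H^1}^2 .
\end{equation}

\textbf{Step 3: coercivity.} Expanding the identity $E(Q+\e)=\lambda^2E$, we find
\begin{equation}\label{en}
2b=2\lambda^2|E|+\int\e_y^2-5\int Q^4\e^2-\frac13\int\e^6+O\Big(\|\e\|_{L^\infty}\int Q\e^2\Big).
\end{equation}
We have $M(\e)\le m-M(Q)+C\delta$, and $m<2M(Q)$. By \eqref{GN}, there is $\gamma=\gamma(m)>0$ such that
\begin{equation}\label{GN2}
\frac13\int f^6\le(1-2\gamma)\int f_y^2\quad\text{whenever }|f|\le|\e| .
\end{equation}
With $f=\e$, this proves \eqref{b}.

Next, put $B=\sqrt A$, $z_1=\tanh(y/B)\,\e$ and $z_2=\mathrm{sech}(y/B)\,\e$. Then
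$$\int\e_y^2=\|z_1'\|^2+\|z_2'\|^2-B^{-2}\|z_2\|^2,\qquad\int\e^6\le\int z_1^6+3\|\e\|_{L^\infty}^4\|z_2\|^2 .$$
Let $o(1)$ denote any quantity which is small when $A$ is large and $\delta$ is small. By \eqref{en}, and by \eqref{GN2} with $f=z_1$,
$$W_0\ge2\gamma\|z_1'\|^2+(Lz_2,z_2)+\int(\omega\e^2-z_2^2)-o(1)\|z_2\|^2 .$$
As in Step 1, Lemma \ref{coer} gives
$$(Lz_2,z_2)\ge(\mu-o(1))\|z_2\|_{H^1}^2-Cb^2 .$$
Since $\omega\ge e^{-2|y|/A}$, we have $\mathrm{sech}^2(y/B)\le(1+o(1))\,\omega$. Hence
$$\int(\omega\e^2-z_2^2)\ge\frac\mu4\int\omega\e^2-\Big(\frac\mu4+o(1)\Big)\|z_2\|^2 .$$
Altogether, $W_0\ge c\|\e\|_*^2-Cb^2$ with $c=c(m)>0$. Now $|b|\lesssim\delta$ and $2|b|\le|W_0|+\|\e\|_*^2$, so the term $Cb^2$ can be absorbed. This gives $W_0\gtrsim\|\e\|_*^2+|b|$. Since $|W-W_0|\le C_A\delta|b|$, we conclude that
\begin{equation}\label{equiv}
\|\e\|_*^2\lesssim W\lesssim\|\e\|_* .
\end{equation}

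As $\delta_0\to0$, the parameters at time $t_1$ approach $\lambda_1$ and $x_1$ in the rescaled sense, and $\|\e(t_1)\|_*\to0$. The proposition follows from \eqref{W}, \eqref{equiv} and a continuity argument. \fim

\section{Blow-up theory}

From now on $A$ is fixed. In the situation of Proposition \ref{trap}, and when $D_+(u_0)<\infty$, define
$$\Phi=X-\pi\bar x,\qquad\bar x=x(t)+\frac{2\lambda}{M(Q)}(\e,yQ),$$
with $X$ as in Proposition \ref{speed}. Since $\int\psi_\pi=\pi$, the quantity $\Phi$ measures how far the leading mass lies ahead of the center of the solitary wave.

\begin{lemm}\label{pos}
If $\delta$ is small, then $\Phi\gtrsim\lambda$.
\end{lemm}

\pf Let $v=Q+\e$. Then
$$\Phi/\lambda=\int_0^\pi\psi_\pi\xi_v\,d\theta+O(\delta).$$
We first show that the labels close to $\pi$ cannot lie very far to the left. Let $\Theta_0/2\le\theta_1<\pi$. Let $h$ be the piecewise affine function with $h(0)=h(\Theta_0)=0$ and $h(\theta_1)=\rho_v(\theta_1)$. The function $\rho_v-h$ vanishes at $0$, $\theta_1$ and $\Theta_0$, and both subintervals have length at most $\theta_1$. By Wirtinger's inequality and \eqref{neg},
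$$\frac\pi{\theta_1}\big(\|\rho_v\|-\|h\|\big)\le\|\rho_v'-h'\|\le\|\rho_v\|+\|h'\| .$$
Since $\|h\|_{H^1}\lesssim\rho_v(\theta_1)$ and $\|\rho_v\|\gtrsim1$, we get $\rho_v(\theta_1)\gtrsim\pi-\theta_1$. By Lemma \ref{coord} and the monotonicity of $\xi_v$,
$$\xi_v(\theta)\ge\xi_v(\Theta_0/2)-C\big(1+|\log(\pi-\theta)|\big),\qquad0<\theta<\pi .$$

Along any sequence of such $v$ with $\|v-Q\|_*\to0$, we have $\theta_v\to\theta_Q$ pointwise. Hence $\xi_v\to\xi_Q$ pointwise on $(0,\pi)$. The lower bound above allows us to apply Fatou's lemma, which gives
$$\liminf\int_0^\pi\psi_\pi\xi_v\ge\int_0^\pi\psi_\pi\xi_Q=\int_0^{\pi/2}\big(\psi_\pi(\theta)-\psi_\pi(\pi-\theta)\big)\xi_Q(\theta)\,d\theta .$$
The last integral is positive, because $\psi_\pi$ is strictly decreasing and $\xi_Q>0$ on $(0,\pi/2)$. \fim

\begin{prop}\label{final}
Assume the hypotheses of Proposition \ref{trap}, with $\delta=\delta(m)$ small, and $D_+(u_0)<\infty$. Then
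$$|E|\,(T-t_1)\lesssim\Phi(t_1)<\infty .$$
\end{prop}

\pf We apply \eqref{pair} with $G=yQ$. Here $LG'=-2Q-2Q^5$, $(\Lambda Q,G)=0$ and $(Q',G)=-M(Q)/2$. The terms containing $q$ then cancel in $\bar x_s$, and we obtain
\begin{equation}\label{center}
\pi\bar x_s=\kappa\lambda\big[M(Q)+4(\e,Q^5)+4b+O(\|z\|^2)\big].
\end{equation}

We turn to $X$. Let $v=Q+\e$ and $y_0=\xi_v(\pi)$, so that $\int_{y_0}^\infty v^2=M(Q)$. By Proposition \ref{speed} and Lemma \ref{coord}, the increments of $X$ are bounded above by the integral, in the time $s$, of
$$\frac23\kappa\lambda\int_{y_0}^\infty v^6\,dy .$$

Although $\e$ is not small in $L^2(\R)$, it is small in $L^2(y_0,\infty)$. Indeed, if $a>0$ and $y_0<-a$, then
$$\int_{y_0}^{-a}v^2=M(Q)-\int_{-a}^\infty v^2\le\int_{-\infty}^{-a}Q^2+C_a\delta .$$
In all cases, therefore,
$$\|\e\|_{L^2(y_0,\infty)}\le2\|Q\|_{L^2(-\infty,-a)}+C_a\delta^{1/2}.$$
Choosing $a$ large and then $\delta$ small, we get
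$$\int_{y_0}^\infty\e^6\le4\|\e\|_{L^2(y_0,\infty)}^4\|\e_y\|^2\le\gamma\|\e_y\|^2 .$$
Since $|\e|\le1$, for a large constant $C$ we have
$$v^6\le(Q^6+6Q^5\e+CQ\e^2)+\e^6,$$
and the expression in parentheses is nonnegative. We may thus integrate that expression over the whole line, which gives
\begin{equation}\label{front}
\frac23\int_{y_0}^\infty v^6\le M(Q)+4(\e,Q^5)+C\|z\|^2+\gamma\|\e_y\|^2 .
\end{equation}

The terms $M(Q)+4(\e,Q^5)$ are the same in \eqref{center} and \eqref{front}, so they cancel in $\Phi$. Using \eqref{b} and $\lambda^3ds=dt$, we arrive at
$$\Phi(t)+4\kappa|E|(t-t_1)\le\Phi(t_1)+C\int_{s(t_1)}^{s(t)}\lambda\|z\|^2\,ds .$$
By Lemma \ref{pos}, $\lambda$ is bounded by a constant times the left side, taken at the same time. Gronwall's inequality and \eqref{trapped} give
$$\Phi(t)+4\kappa|E|(t-t_1)\lesssim\Phi(t_1),\qquad t_1\le t<T .$$
Since $\Phi(t)>0$, the proposition follows. \fim

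We can now prove the results stated in the introduction. By the scaling $u\mapsto\lambda^{1/2}u(\lambda^3t,\lambda x)$, under which \eqref{life} is invariant, we may assume that $E=-1$. We fix $\delta$ as in Proposition \ref{final}, and the corresponding $\delta_0$.

\medskip
\noindent\textbf{Proof of Theorem \ref{T1}. }Suppose that $T=\infty$. Then $N(t)\to\infty$, so \eqref{start} holds for $u_n=u$ and $t_n=n$. By Proposition \ref{entry}, either $u$ or $-u$ satisfies the hypothesis of Proposition \ref{trap} at some time $t_1$. Proposition \ref{final} then gives $T<\infty$, a contradiction.

It remains to prove \eqref{life}. If it fails, there are solutions $u_n$ with mass at most $m$ and energy $-1$, whose lifespans $T_n$ satisfy
$$T_n/(1+D_n)\to\infty,\qquad\text{where }D_n=D(u_n(0)).$$
We may assume that $\Theta_n=\kappa M(u_n)$ converges. Choose $N_n$ such that
$$N_n/(1+D_n)\to\infty,\qquad N_n/T_n\to0 .$$
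Since $N(t)\ge6\kappa t$, for large $n$ there is a time $t_n\lesssim N_n$ with $N(t_n)=N_n$. The definition of $D$ gives
\begin{equation}\label{cheb}
|\xi_{u_n(0)}(\theta)|\lesssim D_n\min(\theta,\Theta_n-\theta)^{-1/2},
\end{equation}
so \eqref{start} holds. By Proposition \ref{entry}, along a subsequence, Propositions \ref{trap} and \ref{final} apply to $\pm u_n$ from some time $t_n'\le t_n$ on.

We estimate $\Phi(t_n')$. Proposition \ref{speed} gives $X(t_n')\le C(D_n+N_n)$. Fix $\chi\in C_c^\infty(0,\pi)$ with $\int\chi=1$. By Proposition \ref{law}, \eqref{neg} and \eqref{cheb},
$$|X_\chi(u_n(t_n'))|\lesssim D_n+N_n .$$
On the other hand, $X_\chi(u_n(t_n'))=\bar x(t_n')+O(\lambda(t_n'))$ by \eqref{conv}, and $\lambda\lesssim1$ by \eqref{b}. Hence $\Phi(t_n')\lesssim N_n$. Proposition \ref{final} now gives $T_n\lesssim N_n$, which contradicts the choice of $N_n$. \fim

\noindent\textbf{Proof of Theorem \ref{T2}. }Since $E<0$, inequality \eqref{GN} bounds $\|u_x\|$ from below. So the integral in the statement does diverge when $T=\infty$.

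By Lemma \ref{coord} and \eqref{neg}, $\|\rho\|^2\ge3\kappa\|u_x\|^2$, and so $N(t)\to\infty$ as $t\to T$. Thus Propositions \ref{entry} and \ref{trap} apply to $u$ or to $-u$. On $[t_1,T)$, the norm $\|u_x\|$ is comparable to $\lambda^{-1}$, and $\lambda\lesssim1$. Hence $\int\lambda^{-2}dt$ and $\int\lambda^{-3}dt$ both diverge. It follows that $s\to\infty$ and, since $x_t=(1+q)\lambda^{-2}$, that $x(t)\to+\infty$.

Formula \eqref{vir}, with $\zeta^2$ in place of $\varphi$, shows that
$$\Big|\frac d{ds}\|z\|^2\Big|\lesssim\|z\|_{H^1}^2 .$$
By \eqref{trapped}, both $\|z\|^2$ and its derivative are integrable in $s$. Therefore $\|z\|\to0$, and $b\to0$ by \eqref{mod}. Then \eqref{b} gives $\lambda\to0$ and $\|\e_y\|\to0$. As $\e$ is bounded in $L^2$, we also have $\|\e\|_{L^\infty}\to0$. \fim

\end{document}
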